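\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\prf}{\noindent{\bf Proof.}\ }
\newcommand{\prfe}{\hspace*{\fill}$\Box$\par\smallskip}
\newcommand{\E}{{\cal E}}
\newcommand{\D}{{\cal D}}
\newcommand{\A}{{\cal A}}
\newcommand{\N}{{\cal N}}
\newcommand{\V}{{\cal V}}
\newcommand{\W}{{\cal W}}
\newcommand{\RH}{{\cal R}}
\newcommand{\K}{{\cal K}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Global stability of transonic shocks\\ in divergent nozzles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using high-order tangential energy estimates, we prove that steady transonic shocks in straight divergent nozzles with prescribed exit pressure are exponentially stable for the time-dependent, non-isentropic Euler equations. The perturbations need not be radial or irrotational, and the shock need not be weak. We assume that no sound ray is trapped, and that either the subsonic region is thin (in two or three dimensions) or the nozzle is narrow (in two dimensions, for $\gamma\le5/3$).
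\end{abstract}

\section{Introduction}
A supersonic stream that enters a divergent nozzle against a suitably high exit pressure passes through a standing shock and leaves at subsonic speed. This is the transonic shock pattern of Courant and Friedrichs \cite{CF}.

Let $n\in\{2,3\}$, $m=n-1$ and $0<r_0<r_s<r_1$. The gas occupies $\Omega=[r_0,r_1]\times\Sigma$, with the flat metric $dr^2+(r/r_s)^2g_\Sigma$. If $n=3$, then $\Sigma$ is the sphere of radius $r_s$ and $\Omega$ is a spherical shell. If $n=2$, then $\Sigma$ is a circle of length $2\theta_0r_s$. In this case $\Omega$ is obtained from the nozzle $\{r_0\le r\le r_1,\ 0\le\theta\le\theta_0\}$ by reflection in its walls, and mirror-symmetric flows in $\Omega$ are flows in the nozzle that slip along the walls. Points of $\Sigma$ are denoted by $x'$, and $\nabla$, $\dv$, $\Delta$ act on $\Sigma$.

The state of the gas is $U=(p,v,w,S)$. Here $p$ is the pressure, $S$ the entropy, and $v\,dr+w$ the velocity, with $w$ a one-form on $\Sigma$. The density is $\rho=p^{1/\gamma}e^{-S}$, where $\gamma>1$. With $a=(r_s/r)^2$ and $D_t=\partial_t+v\partial_r+a\nabla_w$, the Euler equations read
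\begin{equation}\label{euler}
\begin{aligned}
&D_tp+\gamma p\,(v_r+mv/r+a\,\dv w)=0,&\qquad &D_tS=0,\\
&D_tv-a|w|^2/r+p_r/\rho=0,& &D_tw+\nabla p/\rho=0.
\end{aligned}
\end{equation}
They hold on both sides of the unknown shock $r=r_s+\psi(t,x')$. Let $[\,\cdot\,]$ be the jump across the shock and $\tilde v=v-\psi_t-a\,w\cdot\nabla\psi$. The Rankine--Hugoniot conditions are
\begin{equation}\label{rh}
\begin{gathered}
[\rho\tilde v]=0,\qquad \rho\tilde v[v]+[p]=0,\qquad [w]+[v]\nabla\psi=0,\\
\Big[\frac{\gamma p}{(\gamma-1)\rho}+\frac{\tilde v^2}{2(1+a|\nabla\psi|^2)}\Big]=0.
\end{gathered}
\end{equation}
A {\em steady transonic shock} is a pair $\bar U_\pm(r)$ of radial outflows that solve (\ref{euler}) and (\ref{rh}) with $\psi=0$. The upstream flow $\bar U_-$ is supersonic on $[r_0,\infty)$ and the downstream flow $\bar U_+$ is subsonic on a neighborhood of $[r_s,\infty)$. We fix such a pair and prescribe the incoming state and the exit pressure:
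\begin{equation}\label{bc}
U=\bar U_-(r_0)\quad\mbox{at }r=r_0,\qquad p=\bar p_+(r_1)\quad\mbox{at }r=r_1.
\end{equation}

From now on $\bar\rho$, $u$, $c$, $h=c^2/(\gamma-1)$ and $M=u/c$ denote the density, speed, sound speed, enthalpy and Mach number of $\bar U_+$. The quantities $\bar\rho ur^m$ and $h+u^2/2$ are constant, and they take the same values for $\bar U_-$. Since $u_r=-mu/(r(1-M^2))$, the functions $u$ and $M$ decrease, while $c$ and $h$ increase. The Mach numbers on the two sides of the shock are denoted by $M_->1>M_+$. Sound rays behind the shock move in the potential
\begin{equation}\label{pot}
\V=(c^2-u^2)a,\qquad \frac{r\V_r}{\V}=\frac{m(\gamma+1)M^2}{(1-M^2)^2}-2 .
\end{equation}
Let $M_*\in(0,1)$ be the root of $m(\gamma+1)M_*^2=2(1-M_*^2)^2$. We call the flow {\em non-trapping} if $\V_r\ne0$ on $[r_s,r_1]$, that is, if
\begin{equation}\label{nt}
M_+<M_*\qquad\mbox{or}\qquad M(r_1)>M_*.
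\end{equation}
For example, if $n=2$, $\gamma=7/5$ and $M_-\ge2$, then (\ref{nt}) holds for every $r_1$.

The system (\ref{euler}) has no dissipation. Sound waves may steepen into new shocks, and the moving front keeps producing vorticity and entropy, which generate sound in turn. Any decay has to come from the front and from the exit.

We begin by fixing the front. Put $\eps=r_1/r_s-1$ and choose units in which $r_1-r_s=1$ and $\bar\rho=c=1$ at $r_s$. Then $r_s=1/\eps$. For $0\le x\le1$ define
\[
W(t,x,x')=(U-\bar U_+)\big(t,\,r_s+x+(1-x)\psi(t,x'),\,x'\big),\qquad X=(W,\psi,\psi_t,\nabla\psi).
\]
The supersonic flow does not feel the shock, so its perturbation $W_-=U-\bar U_-$ can be found beforehand on all of $\Omega$. Let $Y=W_-(t,r_s+\psi,x')$. The problem becomes
\begin{align}
L(X)W:=W_t+A_1(x,X)W_x+A_2(x,X)\cdot\nabla W+A_3(x,X)W&=0,\label{int}\\
\RH(X,Y)&=0\quad\mbox{at }x=0,\label{shock}\\
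W_p&=0\quad\mbox{at }x=1.\label{exit}
\end{align}
Here $W_p$ is the pressure component of $W$, and $\RH$ collects the left sides of (\ref{rh}). The maps $A_i$ and $\RH$ are smooth for small $X,Y$, the matrix $A_1$ is invertible, and $\RH(0,0)=0$. The linearized boundary operator is
\[
B(X,Y)(V,\varphi):=\partial_X\RH(X,Y)\,(V,\varphi,\varphi_t,\nabla\varphi).
\]
We write $L_0=L(0)$ and $B_0=B(0,0)$.

\noindent{\em Notation.} The letter $Z$ stands for $\partial_t$ or for the Lie derivative along one of the basic infinitesimal rotations of $\Sigma$. A product of $|\alpha|$ such operators is written $Z^\alpha$. These derivatives are tangent to the front and to the exit. Let $\Gamma_T=(-\infty,T]\times\Sigma$ and $Q_T=\Gamma_T\times[0,1]$. For $K\ge1$ we set
\[
\|V\|_s=\sum_{j+|\alpha|\le s}\|e^{-Kt}\partial_x^jZ^\alpha V\|_{L^2(Q_T)},\qquad
|\varphi|_s=\sum_{|\alpha|\le s}\|e^{-Kt}Z^\alpha\varphi\|_{L^2(\Gamma_T)}.
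\]
If $V$ is defined on $Q_T$, then $|V|_s$ refers to its trace at $x=0$. Solutions will be extended to negative times. Their {\em high-order energy} and {\em decay norm} are
\begin{align}
\E_{s,K}(T)&=K^{1/2}\|W\|_s+|W|_s+|\psi|_{s+1},\label{energy}\\
\D_\kappa(T)&=\|e^{\kappa t}W\|_{L^2(Q_T)}+\|e^{\kappa t}\psi\|_{L^2(\Gamma_T)}.\label{decaynorm}
\end{align}

Initial data $(W_-,W,\psi)|_{t=0}$ are always $C^\infty$. They are {\em compatible} if the time derivatives computed formally from (\ref{euler}) and from $[\rho\tilde v]=0$ satisfy (\ref{rh}) and (\ref{bc}) to infinite order. For instance, any perturbation with $\psi(0)=0$ that is supported away from $r=r_0,r_s,r_1$ is compatible. Our main result is as follows.

\begin{theorem}\label{main}
Consider a steady transonic shock in one of the following two situations.
\begin{enumerate}
\item[\rm(a)] $n\in\{2,3\}$, $\gamma>1$, $M_+\ne M_*$, and $r_1/r_s-1$ is smaller than a positive constant depending only on $n,\gamma,M_-$.
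\item[\rm(b)] $n=2$, $1<\gamma\le5/3$, condition {\rm(\ref{nt})} holds, and $\theta_0$ is smaller than a positive constant depending only on $\gamma,M_-,r_1/r_s$.
\end{enumerate}
Then there are an integer $N$ and constants $\delta_0,\kappa_0,T_0,C>0$ with the following property. For all compatible data with
\[
\delta:=\|W_-(0)\|_{C^N}+\|W(0)\|_{C^N}+\|\psi(0)\|_{C^N}\le\delta_0,
\]
the problem {\rm(\ref{euler})--(\ref{bc})} has a unique global solution that is smooth on each side of a single smooth shock. The upstream flow equals $\bar U_-$ for $t\ge T_0$, and
\begin{equation}\label{conclusion}
\|W(t)\|_{C^1}+\|\psi(t)\|_{C^2}\le C\delta e^{-\kappa_0t},\qquad t\ge0.
\end{equation}
\end{theorem}

The proof rests on a criterion that involves no smallness of the geometry. We call the shock {\em mode stable} if the problem $L_0W=0$, $B_0(W,\psi)=0$, (\ref{exit}) has no nonzero smooth solution $e^{\lambda t}(\hat W(x,x'),\hat\psi(x'))$ with $\re\lambda\ge0$.

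\begin{theorem}\label{crit}
Let $n\in\{2,3\}$ and $\gamma>1$. The conclusion of Theorem \ref{main} holds for every steady transonic shock that is non-trapping and mode stable.
\end{theorem}

The steady theory of these shocks is well developed. Their persistence under stationary multidimensional perturbations is studied, for example, in \cite{LXY} and \cite{LiuXuYuan}. Stability in time has been proved in one space variable. Liu \cite{Liu} treated the quasi-one-dimensional model by the random choice method. Xin and Yin \cite{XY} proved global stability in divergent nozzles, and instability in convergent ones, for symmetric flows. Rauch, Xie and Xin \cite{RXX} obtained exponential stability for the isentropic quasi-one-dimensional model without assuming a weak shock or a slowly varying nozzle. The last two papers are the closest to ours.

Without symmetry, the theory of Majda \cite{Ma1,Ma2} and M\'etivier \cite{Me} gives shock fronts for a short time. A local result for normal shocks of potential flow in a nozzle is in \cite{FXX}. Global multidimensional shocks have been constructed for irrotational models in unbounded domains \cite{Go,GR}. We know of no earlier global-in-time stability theorem for a transonic shock of the full Euler system under non-radial perturbations. Radial stability does not settle the question: the related standing accretion shock is found numerically to have unstable non-radial modes, driven by the interaction of advected and acoustic waves \cite{Fo}.

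We take our main idea from the work of Had\v{z}i\'c and Guo on the Stefan problem \cite{HG}. After the free boundary is flattened, one differentiates only in tangential directions and recovers normal derivatives from the equation. Tangential derivatives commute with the linearized problem, so all commutators are quadratic. Here this gives
\[
\E_{s,K}\le C_s(\mbox{data})+C_s\|(X,Y)\|_{W^{1,\infty}}\E_{s,K}.
\]
In contrast with \cite{HG}, the estimate allows growth like $e^{Kt}$. What matters is that $K$ {\em does not depend on $s$}. It is then enough to prove linear decay at some rate $\kappa>0$ with some finite loss of derivatives, because for $s\gg K/\kappa$ interpolation closes the argument. Such a balance between a growing high norm and a decaying low norm was used in \cite{GT} and, with exponential rates, in \cite{Fa}.

To prove linear decay we remove the advected waves and show that both the shock and the exit absorb the remaining sound. The variables $F,G$ and the conserved quantity of Section \ref{sec:id} are adapted from \cite{Fo}. The planar computation in Lemma \ref{thin} is a finite-length version of the classical one \cite{Er}.

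Some cases remain open. We do not treat trapping flows, and we do not verify mode stability for nozzles that are both long and wide. In a nozzle with walls, the data must have a smooth mirror extension. No attempt is made to optimize $N$.

Section \ref{sec:id} reduces the linearized equations to a model problem. Section \ref{sec:local} contains the local theory, and Section \ref{sec:energy} the high-order estimate. In Section \ref{sec:lin} we prove linear decay and mode stability. The two theorems are proved in Section \ref{sec:global}.

\section{Linearized identities}\label{sec:id}
In this section the steady quantities and $a$ are evaluated at $r=r_s+x$, and a prime denotes $\partial_x$. For fixed $n,\gamma,M_-$ they are smooth functions of $\eps x$. Let $u_-$ be the upstream speed at the shock, and set
\[
\beta=\frac{u(0)}{u_-},\qquad z=\frac{\gamma-1}2(1-\beta),\qquad \nu=m\eps u(0).
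\]
The normal shock relations for an ideal gas can be written as
\begin{equation}\label{normal}
M_+^2=\frac{\beta}{1+z},\qquad \beta-z=M_-^{-2},\qquad \frac{\gamma-1}{\gamma+1}<\beta<1.
\end{equation}
We write $W=(\bar\rho P,v,w,\sigma)$, so that $v$ now denotes a perturbation, and we put
\[
F=P+uv,\qquad G=P/c^2+v/u,\qquad D=\partial_t+u\partial_x,\qquad \phi_0=(u_--u(0))\psi .
\]

\begin{lemma}\label{lin}
Up to invertible linear combinations, the equations $L_0W=0$ are
\begin{equation}\label{lin1}
c^{-2}P_t+uG'+a\,\dv w=0,\quad v_t+F'+h'\sigma=0,\quad Dw+\nabla P=0,\quad D\sigma=0,
\end{equation}
and the conditions $B_0(W,\psi)=0$ at $x=0$ are
\begin{equation}\label{lin2}
G-\sigma=\frac{\beta}{u^2}\partial_t\phi_0,\quad F=-(\beta\partial_t+\nu)\phi_0,\quad w=\nabla\phi_0,\quad F+h\sigma=-\partial_t\phi_0 .
\end{equation}
\end{lemma}
\prf
We subtracted $\bar U_+$ before changing variables, so $L_0$ is the linearization of (\ref{euler}) at $\bar U_+$. The first variations of $\gamma^{-1}\log p$, of $\log\rho$ and of the enthalpy are $P/c^2$, $P/c^2-\sigma$ and $P+h\sigma$. Divide the pressure equation by $\gamma p$ and use $\bar\rho'/\bar\rho+m/r=-u'/u$. This gives the first equation of (\ref{lin1}). The variation of $p_r/\rho$ is $P'+h'\sigma$, which gives the second. The other two are immediate.

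The flows $\bar U_\pm$ have the same mass flux and Bernoulli constant at every $r$. Hence the mass and energy conditions linearize to
\[
\bar\rho u(G-\sigma)=\bar\rho(1-\beta)\psi_t,\qquad F+h\sigma=(u-u_-)\psi_t .
\]
The variation of $\rho\tilde v$, computed on the upstream side, is $-\bar\rho(\nu\psi+\beta\psi_t)$. Both steady flows satisfy the radial momentum equation, so the terms containing their $r$-derivatives cancel in the second condition of (\ref{rh}). It becomes $F+(u_--u)(\nu\psi+\beta\psi_t)=0$. The third condition gives $w=(u_--u)\nabla\psi$.
\prfe

Define $\phi$ by $D\phi=-P$ and $\phi|_{x=0}=\phi_0$. Then $w-\nabla\phi$ is annihilated by $D$ and vanishes at $x=0$. We replace $\partial_t$ by $\lambda\in\mathbb C$ and expand in eigenfunctions of $-\Delta$. The eigenvalues are $k^2$, $k\in\K$, where
\[
\K=\{j\pi\eps/\theta_0\}_{j\ge0}\quad(n=2),\qquad \K=\{\eps\sqrt{j(j+1)}\}_{j\ge0}\quad(n=3).
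\]
Allowing for sources, we arrive at the following model problem on $[0,1]$, in which $D=\lambda+u\partial_x$:
\begin{gather}
\lambda c^{-2}P+uG'-k^2a\phi=f_1,\quad \lambda v+F'+h'\sigma=f_2,\quad D\sigma=f_3,\quad D\phi=-P,\label{m1}\\
\left.\begin{aligned}
F&=-(\beta\lambda+\nu)\phi+g_1\\
\sigma&=((\gamma-1)\nu-2z\lambda)\phi+g_2\\
G&=((\gamma-1)\nu+(1-z)\lambda)\phi+g_3
\end{aligned}\right\}\quad\mbox{at }x=0,\label{m2}\\
P(1)=0.\label{m3}
\end{gather}
Put $\N=\|f\|_{L^2(0,1)}+|g|$. Since $(1-M^2)P=F-u^2G$, the relations (\ref{m2}) and (\ref{normal}) give
\begin{equation}\label{P0}
P(0)=-\frac{2M_+^2\lambda+(1+(\gamma-1)M_+^2)\nu}{1-M_+^2}\,\phi(0)+O(|g|).
\end{equation}
Solve the initial value problem (\ref{m1})--(\ref{m2}) with $f=g=0$ and $\phi(0)=1$, and define
\[
E_\eps(\lambda,k):=P(1).
\]
This function is entire in $\lambda$, real for real $\lambda$, and jointly continuous in $\lambda$, $k\ge0$ and $\eps\ge0$. The model problem is uniquely solvable exactly when $E_\eps(\lambda,k)\neq0$. Thus mode stability is equivalent to
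\begin{equation}\label{ms}
E_\eps(\lambda,k)\ne0\qquad\mbox{for }\re\lambda\ge0,\ k\in\K.
\end{equation}

\begin{lemma}\label{wave}
Let $\tau(x)=\int_0^x1/u$ and $\sigma_0=((\gamma-1)\nu-2z\lambda)\phi(0)$. If $\re\lambda$ and $\eps$ range over bounded sets, every solution of {\rm(\ref{m1})--(\ref{m2})} satisfies
\begin{equation}\label{weq}
\W\phi:=u(\phi'/u)'-D(c^{-2}D\phi)-k^2a\phi=\sigma_0\,u\big(hu^{-2}e^{-\lambda\tau}\big)'+f_0,
\end{equation}
with $\|f_0\|_{L^2}\le C(1+|\lambda|)\N$.
\end{lemma}
\prf
Let $b=F+h\sigma+\lambda\phi$ and $\tilde\sigma=\sigma-\sigma_0e^{-\lambda\tau}$. By (\ref{m1}) and (\ref{m2}),
\[
Db=uf_2+hf_3,\quad b(0)=g_1+h(0)g_2,\qquad D\tilde\sigma=f_3,\quad\tilde\sigma(0)=g_2 .
\]
Hence $b$ and $\tilde\sigma$ are $O(\N)$ in $L^\infty$ and $O((1+|\lambda|)\N)$ in $H^1$. The first equation of (\ref{m1}) is $D(P/c^2)+u(v/u)'-k^2a\phi=f_1$. We substitute
\begin{equation}\label{recover}
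P=-D\phi,\qquad uv=u\phi'-h\sigma+b
\end{equation}
and obtain (\ref{weq}).
\prfe

The operator $\W$ has a convenient normal form. Set
\[
\Theta(x)=\int_0^x\frac{u}{c^2-u^2},\qquad \ell(x)=\int_0^x\frac{c}{c^2-u^2},
\]
and denote $d/d\ell$ by a dot. Completing the square, we find
\[
\frac{\W\phi}{u}=(\partial_x-\lambda\Theta')\Big(\frac{1-M^2}{u}(\partial_x-\lambda\Theta')\phi\Big)-\frac{\lambda^2+k^2\V}{u(c^2-u^2)}\phi .
\]
The Liouville transformation therefore gives
\begin{align}
\W\big(e^{\lambda\Theta}\sqrt{uc}\,y\big)&=\frac{e^{\lambda\Theta}\sqrt{uc}}{c^2-u^2}\big(\ddot y-(\lambda^2+k^2\V+q)y\big),\label{liou1}\\
D\big(e^{\lambda\Theta}\sqrt{uc}\,y\big)&=\frac{e^{\lambda\Theta}\sqrt{uc}}{1-M^2}\big(M\dot y+\lambda y+O(\eps)y\big),\label{liou2}
\end{align}
where $q=\sqrt{uc}\,\partial_\ell^2(uc)^{-1/2}$ is real and $O(\eps^2)$.

\section{Local theory and the basic estimates}\label{sec:local}
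We use three published results.

(I) Consider, in a half-space with non-characteristic boundary, a symmetrizable hyperbolic operator $L$ with characteristics of constant multiplicity, and a boundary operator $B(V,\varphi)=b_0V+b_1\cdot\nabla_{t,x'}\varphi$. Suppose that the coefficients depend smoothly on a parameter, and that for one value of it the constant coefficient problem is uniformly stable in Majda's sense. Let the parameter be a Lipschitz function of time and space with values close to that one. Then
\begin{equation}\label{L2}
K^{1/2}\|V\|_0+|V|_0+K|\varphi|_0+|\varphi|_1\le C\big(K^{-1/2}\|LV\|_0+|B(V,\varphi)|_0\big)
\end{equation}
for all $T$, all $K\ge K_0$ and all $V,\varphi\in e^{Kt}H^1$. The constants $C,K_0$ depend on the parameter function only through its Lipschitz norm. See \cite[Section 3]{Me} and \cite[Chapter 12]{BS}; the estimate goes back to \cite{Ma1}.

(II) For the non-isentropic Euler equations of an ideal polytropic gas, every compressive planar shock is uniformly stable \cite{Ma1}, \cite[Chapter 15]{BS}.

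(III) Smooth compatible data containing a uniformly stable shock give rise, for a short time, to a unique piecewise smooth solution with a smooth front \cite{Ma2}, \cite[Section 4]{Me}. The same holds at a fixed non-characteristic boundary with a maximal strictly dissipative boundary condition \cite[Chapter 11]{BS}. By finite speed of propagation these statements are local in space. We shall need no lower bound for the time of existence.

\begin{lemma}\label{basic}
There are $\delta_1>0$ and $C,K_0\ge1$ such that, if
\[
\A:=\|X\|_{W^{1,\infty}(Q_T)}+\|Y\|_{W^{1,\infty}(\Gamma_T)}\le\delta_1,
\]
then {\rm(\ref{L2})} holds on $Q_T$ with $L=L(X)$ and $B=B(X,Y)$, for all $K\ge K_0$ and all $V,\varphi\in e^{Kt}H^1$ with $V_p=0$ at $x=1$. The constants $C,K_0$ depend only on $n,\gamma,M_-$ and on an upper bound for $\eps$.
\end{lemma}
\prf
Take a partition of unity on $[0,1]\times\Sigma$ at a small fixed scale, with bounded overlap. If $\Sigma$ is a short circle, first pass to a multiple cover. The curvature of $\Sigma$ and the derivatives of the steady flow are bounded when $\eps$ is bounded, so all choices can be made uniformly.

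On a patch meeting $x=0$, use normal coordinates and an orthonormal frame on $\Sigma$. The principal parts of $L$ and $B$ are then close to those of the problem linearized at a planar shock, with zero upstream perturbation. All upstream characteristics run into the shock, so this one-sided problem is uniformly stable by (II). Thus (I) applies.

On the other patches we use the symmetrizer $S_0=\mathrm{diag}(1/(\gamma p),\rho,\rho a,1)$ and integrate by parts. Up to a positive factor, the outgoing energy flux at $x=1$ is
\[
(u+W_v)\,V\cdot S_0V+2V_pV_v .
\]
It is positive definite on $\{V_p=0\}$. Exactly one characteristic enters at the exit, so (\ref{exit}) is maximal strictly dissipative.

We sum the squares of the local estimates. The cut-offs and the terms of order zero add $C(K^{-1/2}\|V\|_0+|\varphi|_0)$ to the right side of (\ref{L2}). This is absorbed for large $K$.
\prfe

\begin{lemma}\label{ext}
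Let $s\ge2$ and $N=2s+6$, and take compatible data with $\delta>0$ small. Then $W_-$ exists for all $t\ge0$ and vanishes on $\Omega$ for $t\ge T_0$. The problem {\rm(\ref{int})--(\ref{exit})} has a smooth local solution. The functions $W_-,W,\psi$ extend smoothly to $t<0$ in such a way that they vanish for $t\le-1$, {\rm(\ref{exit})} remains true, and
\begin{equation}\label{extb}
\|W_-\|_{C^{s+1}(\mathbb R\times\Omega)}+\|(W,\psi)\|_{C^{s+1}(\{t\le0\})}\le C\delta .
\end{equation}
In particular $f:=L(X)W$ and $g:=\RH(X,Y)$ are smooth, are supported in $-1\le t\le0$, and have $C^s$ norms at most $C\delta$.
\end{lemma}
\prf
Compatibility at the non-characteristic entrance means that $W_-(0)$ vanishes to infinite order at $r_0$. Extend it by zero to $r<r_0$, and with compact support to $r>r_1$. For small data, the Cauchy problem for this symmetric hyperbolic system has a smooth solution on any prescribed finite time interval, with $C^{N-2}$ norm $O(\delta)$. Since $\bar U_-$ is supersonic, the inner edge of the support moves outward with a speed bounded from below. It has passed $r_1$ by a time $T_0$ that depends only on the steady flow. After that time we continue $W_-$ by zero on $\Omega$. The local solution $(W,\psi)$ is provided by (III).

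The condition $[\rho\tilde v]=0$ expresses $\psi_t$ as a smooth function of $W,\psi,\nabla\psi,Y$ that vanishes at the origin. Together with (\ref{int}), this shows that the coefficients $V_j=\partial_t^j(W_-,W,\psi)|_{t=0}$ are $O(\delta)$ in $C^{s+1}$ for $j\le s+1$. For $t<0$ we use Borel's series $\sum_j\chi(t/t_j)t^jV_j/j!$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. We take $t_j=1$ for $j\le s+1$. The other $t_j$ are taken so small that the series converges in $C^\infty$ and its tail is at most $\delta$ in $C^{s+1}$. Each term satisfies (\ref{exit}).
\prfe

We record two inequalities for smooth functions that vanish for $t\le-1$. Integration by parts in time gives $K\|V\|_0\le\|V_t\|_0$, and hence
\begin{equation}\label{poin}
K\|V\|_{s-1}\le\|V\|_s .
\end{equation}
If $\partial^{\alpha_i}$ are products of the operators $Z$ and $\partial_x$ with $\sum|\alpha_i|\le s$, then
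\begin{equation}\label{moser}
\Big\|\prod_i\partial^{\alpha_i}V_i\Big\|_0\le C\sum_i\|V_i\|_s\prod_{j\ne i}\|V_j\|_{L^\infty},
\end{equation}
with $C$ independent of $K$ and $T$. To see this, apply Moser's inequality on cubes of side comparable to $1/K$, on which the weight is comparable to a constant. Then sum over the cubes and use (\ref{poin}). Both inequalities also hold on $\Gamma_T$.

\section{Energy estimates}\label{sec:energy}
\begin{lemma}\label{high}
Let $W,\psi,Y$ be smooth for $t\le T$ and vanish for $t\le-1$. Suppose that $L(X)W=f$, $\RH(X,Y)=g$, {\rm(\ref{exit})} holds and $\A\le\min(\delta_1,1)$. Then for every $s\ge2$ and every $K\ge K_0$,
\begin{equation}\label{highest}
\E_{s,K}\le C_s\big(\|f\|_s+|g|_s+|Y|_s\big)+C_s\A K^{-1/2}\E_{s,K}.
\end{equation}
Here $K_0$ is the constant of Lemma \ref{basic}, and $C_s$ is independent of $K$ and $T$.
\end{lemma}
\prf
Note first that $\|X\|_s+|X|_s\le C\E_{s,K}$. The maps $A_i$ and $\RH$ are equivariant under time translations and rotations of $\Sigma$. Therefore $Z$ acts on $A_i(x,X)$ and $\RH(X,Y)$ by the chain rule, through $X$ and $Y$ only. Fix $\alpha$ with $|\alpha|=s$.

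{\bf Interior terms.} We have $L(X)Z^\alpha W=Z^\alpha f-[Z^\alpha,L(X)]W$. Each term of the commutator is a bounded coefficient times a product of derivatives of at least two of the functions $ZX$, $W$, $\partial W$. These derivatives have total order at most $s-1$. By (\ref{moser}),
\[
\|L(X)Z^\alpha W\|_0\le\|f\|_s+C\A\|X\|_s .
\]

{\bf Boundary terms.} The difference
\[
Z^\alpha g-B(X,Y)(Z^\alpha W,Z^\alpha\psi)-\partial_Y\RH(X,Y)Z^\alpha Y
\]
consists of products of at least two derivatives of $ZX$ and $ZY$, of total order at most $s-2$. By (\ref{moser}) and (\ref{poin}),
\[
|B(X,Y)(Z^\alpha W,Z^\alpha\psi)|_0\le|g|_s+C|Y|_s+C\A K^{-1}|X|_s .
\]
The function $Z^\alpha W$ satisfies (\ref{exit}), so Lemma \ref{basic} applies. Derivatives of lower order are controlled by $\|V\|_0\le\|V_t\|_0$. We conclude that
\[
K^{1/2}\sum_{|\alpha|\le s}\|Z^\alpha W\|_0+|W|_s+|\psi|_{s+1}
\]
is bounded by the right side of (\ref{highest}).

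{\bf Normal derivatives.} Since $A_1$ is invertible, $W_x=\Phi(x,X)\Xi$, where $\Phi$ is smooth and $\Xi=(W_t,\nabla W,W,f)$. The equation also shows that $\|\Xi\|_{L^\infty}\le C\A$. Apply $\partial_x^{j-1}Z^\alpha$ with $j+|\alpha|\le s$. The terms in which $X$ is not differentiated are bounded by $C\|f\|_{s-1}$ and by derivatives of $W$ of order at most $s$ that contain at most $j-1$ factors $\partial_x$. By (\ref{moser}) for $\partial X$ and $\Xi$, the other terms are at most $C\A(\|X\|_{s-1}+\|f\|_{s-1})$. Induction on $j$ gives
\[
\|W\|_s\le C\Big(\sum_{|\alpha|\le s}\|Z^\alpha W\|_0+\|f\|_{s-1}+\A\|X\|_{s-1}\Big).
\]
We multiply by $K^{1/2}$ and use (\ref{poin}) to finish the proof.
\prfe

\section{The linearized nozzle problem}\label{sec:lin}
Fix $n,\gamma,M_-$, and fix $\bar\eps>0$ such that (\ref{nt}) holds for $\eps=\bar\eps$. By (\ref{pot}), $\dot\V$ has one sign and
\begin{equation}\label{mono}
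|\dot\V|\ge\eps/C\qquad\mbox{for }0<\eps\le\bar\eps .
\end{equation}
Write $\lambda=\xi+i\eta$ and $\zeta=(\eta^2+k^2)^{1/2}$, and let $K_1=2K_0$.

Suppose first that $\xi\ge K_1$ and $k\in\K$. Given a solution of the model problem and an eigenfunction $e_k$ of $-\Delta$, set
\begin{equation}\label{lift}
W=e^{\lambda t}(\bar\rho Pe_k,\,ve_k,\,\phi\nabla e_k,\,\sigma e_k),\qquad \phi_0=e^{\lambda t}\phi(0)e_k .
\end{equation}
Lemma \ref{basic} with $X=Y=0$, $T=0$ and $K=\xi/2$ yields
\begin{equation}\label{far}
\|(P,v,k\phi,\sigma)\|_{L^2}+|\phi(0)|\le C\N,\qquad\mbox{and so}\quad E_\eps(\lambda,k)\ne0 .
\end{equation}
The next lemma treats high frequencies in the remaining strip.

\begin{lemma}\label{hf}
There are $c_0,\zeta_0,C>0$, depending only on $n,\gamma,M_-,\bar\eps$, with the following property. If $0<\eps\le\bar\eps$, $-c_0\eps\le\xi\le K_1$, $k\ge0$ and $\zeta\ge\zeta_0$, then every solution of {\rm(\ref{m1})--(\ref{m3})} satisfies
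\[
\|(P,v,\sigma)\|_{L^2}+\zeta\|\phi\|_{L^\infty}\le C\zeta^4\N .
\]
In particular $E_\eps(\lambda,k)\ne0$.
\end{lemma}
\prf
We assume that $-1\le\xi\le K_1$ and that $\zeta$ is large. Then $|e^{\lambda\tau}|$ and $|e^{\lambda\Theta}|$ are bounded from above and below. In this proof $\|\cdot\|$ is the $L^2$ norm on an interval, and all constants are uniform in $\eps$.

{\bf Removal of the advected wave.} For any function $A(x)$,
\[
e^{\lambda\tau}\W(e^{-\lambda\tau}A)=\Pi A+(\lambda L_1+L_2)A,\qquad \Pi=\lambda^2u^{-2}-k^2a,
\]
where $L_j$ is a differential operator of order $j$ independent of $\lambda$ and $k$. In our strip $|\Pi|\ge\zeta^2/C$. Define
\[
A^{(0)}=\Pi^{-1}\big(-\lambda hu^{-2}+u(hu^{-2})'\big),\qquad A^{(j+1)}=-\Pi^{-1}(\lambda L_1+L_2)A^{(j)} .
\]
Then $A^{(j)}$ and all its derivatives are $O(\zeta^{-1-j})$. Put $A=\sum_{j\le4}A^{(j)}$ and define $y$ by
\[
\phi=\sigma_0Ae^{-\lambda\tau}+e^{\lambda\Theta}\sqrt{uc}\,y .
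\]
With $\vartheta=\eta^2/(\eta^2+M_+^2k^2)\in[0,1]$ we have
\[
\sigma_0A(0)=\big((1-\beta)\vartheta+O(\zeta^{-1})\big)\phi(0),\qquad
D(\sigma_0Ae^{-\lambda\tau})=\sigma_0uA'e^{-\lambda\tau}=O(|\phi(0)|).
\]
Since $1-(1-\beta)\vartheta\ge\beta$, the numbers $|y(0)|$ and $|\phi(0)|$ are comparable.

We regard $y$ as a function of $\ell\in[0,\ell_1]$, where $\ell_1=\ell(1)$, and put $I^2=|y(0)|^2+|y(\ell_1)|^2$. Lemma \ref{wave} and (\ref{liou1}) give
\begin{equation}\label{schr}
\ddot y=(\lambda^2+k^2\V+q)y+R,\qquad \|R\|\le C(\zeta^{-3}|y(0)|+\zeta\N).
\end{equation}
From $D\phi=-P$, (\ref{m3}), (\ref{P0}) and (\ref{liou2}) we obtain
\begin{equation}\label{imp}
\dot y(0)=i\eta\alpha_0y(0)+O(|y(0)|+\N),\qquad \dot y(\ell_1)=-i\eta\alpha_1y(\ell_1)+O(I),
\end{equation}
where
\[
\alpha_0(\vartheta)=\frac1{M_+}\Big(\frac{2M_+^2}{1-(1-\beta)\vartheta}-1\Big),\qquad \alpha_1=\frac1{M|_{x=1}} .
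\]
The function $\alpha_0$ is real, bounded and increasing. It is positive at $\vartheta=1-M_+^2$, because (\ref{normal}) implies
\[
2M_+^2-1+(1-\beta)(1-M_+^2)=M_+^2(\beta-z)=M_+^2/M_-^2 .
\]
Fix $0<\vartheta_1<1-M_+^2$ with $\alpha_0(\vartheta_1)>0$. Observe that $\vartheta=1-M_+^2$ exactly when $\eta^2=k^2\V(0)$.

{\bf Energy identities.} Multiply (\ref{schr}) by $\bar y$, integrate, and use (\ref{imp}). The real and imaginary parts are
\begin{align}
\|\dot y\|^2+\int(k^2\V-\eta^2)|y|^2&=O\big(\|y\|^2+I^2+\N^2+\|R\|\|y\|\big),\label{real}\\
\eta\big(\alpha_0|y(0)|^2+\alpha_1|y(\ell_1)|^2+2\xi\|y\|^2\big)&=O\big(I^2+\N^2+\|R\|\|y\|\big).\label{imag}
\end{align}
If $\eta^2\le\frac12k^2\min\V$, then (\ref{real}) and $I^2\le C\|y\|\|y\|_{H^1}$ give $\|y\|_{H^1}\le C\N$. In what follows we may therefore assume that $|\eta|\ge\zeta/C$.

{\bf Absorption at the boundary.} With $\xi_\pm=\max(\pm\xi,0)$, we claim that
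\begin{equation}\label{absorb}
I^2+\xi_+\|y\|^2\le C(\xi_-+\zeta^{-3})\|y\|^2+C\zeta^3\N^2 .
\end{equation}
For $\vartheta\ge\vartheta_1$ this follows from (\ref{imag}) and Young's inequality.

For $\vartheta<\vartheta_1$ we have $\re(\lambda^2+k^2\V+q)\ge\zeta^2/C$ on an interval $[0,\ell_0]$ of fixed length. Let $\chi=(1-\ell/\ell_0)_+$, multiply (\ref{schr}) by $\chi^4\bar y$, and take the real part. Together with the trace inequality this gives
\[
\frac{\zeta}{C}|y(0)|^2\le\int\chi^4\big(|\dot y|^2+\zeta^2|y|^2\big)\le C\Big(\int\chi^2|y|^2+|y(0)|^2+\N^2\Big).
\]
For any $\varrho>0$ we have $\chi^2\le\varrho\zeta^2\chi^4+\varrho^{-1}\zeta^{-2}$. Taking $\varrho$ small, we find $|y(0)|^2\le C\zeta^{-3}\|y\|^2+C\N^2$. Now (\ref{absorb}) follows from (\ref{imag}), whatever the sign of $\alpha_0$.

{\bf Control of the interior.} We use a multiplier of Morawetz type. Let $\omega=\ell+1$ if $\dot\V<0$, and $\omega=\ell-\ell_1-1$ if $\dot\V>0$. By (\ref{mono}), $-\omega\dot\V\ge\eps/C$. Equation (\ref{schr}) implies
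\begin{align*}
&\frac d{d\ell}\Big\{\omega\big(|\dot y|^2-(\re\lambda^2+k^2\V)|y|^2\big)+\re(\dot y\bar y)\Big\}\\
&\quad=2|\dot y|^2-k^2\omega\dot\V|y|^2+2\omega\,\re\big((2i\xi\eta y+qy+R)\bar{\dot y}\big)+q|y|^2+\re(R\bar y).
\end{align*}
We integrate and use (\ref{imp}) and $q=O(\eps^2)$:
\[
\|\dot y\|^2+\eps k^2\|y\|^2\le C\zeta^2\big(I^2+\xi^2\|y\|^2+\N^2\big)+C\eps\|y\|^2+C\|R\|\|y\| .
\]
Next, $\|y\|^2\le C(\|\dot y\|^2+I^2)$, and (\ref{real}) multiplied by $\eps$ bounds $\eps\eta^2\|y\|^2$. After absorbing the last two terms we arrive at
\[
\|\dot y\|^2+(1+\eps\zeta^2)\|y\|^2\le C\zeta^2\big(I^2+\xi^2\|y\|^2+\N^2\big).
\]
Since $\xi^2\le C(\xi_++\xi_-)$, the estimate (\ref{absorb}) bounds the right side by
\[
C(\xi_-\zeta^2+\zeta^{-1})\|y\|^2+C\zeta^5\N^2 .
\]
If $\xi_-\le c_0\eps$ with $c_0$ small, the first term is absorbed.

In all cases, therefore, $\|y\|_{H^1}\le C\zeta^{5/2}\N$. It follows that $\zeta\|\phi\|_{L^\infty}+\|\phi'\|+|\sigma_0|\le C\zeta^{7/2}\N$, and (\ref{recover}) gives the bounds for $P$ and $v$.
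\prfe

\noindent{\bf Remark.} For a non-trapping flow, (\ref{ms}) can thus fail only for finitely many pairs $(\lambda,k)$.

\begin{lemma}\label{decay}
Suppose that the shock is non-trapping and mode stable. There are $\kappa,C>0$ such that for every $T\ge0$ and every smooth $(W,\psi)$ on $Q_T$ that vanishes for $t\le-1$ and satisfies {\rm(\ref{exit})},
\[
\D_\kappa(T)\le C\|e^{\kappa t}L_0W\|_{H^8(Q_T)}+C\|e^{\kappa t}B_0(W,\psi)\|_{H^8(\Gamma_T)} .
\]
\end{lemma}
\prf
Only finitely many $k\in\K$ are at most $\zeta_0$. By (\ref{ms}), (\ref{far}) and Lemma \ref{hf}, there is $0<\kappa<c_0\eps$ such that $E_\eps(\lambda,k)\neq0$ for $\xi\ge-\kappa$ and $k\in\K$. In this half-plane the solution of the model problem depends holomorphically on $\lambda$, and
\begin{equation}\label{res}
\|(P,v,k\phi,\sigma)\|_{L^2}+|\phi(0)|\le C(1+|\lambda|+k)^4\N .
\end{equation}

Consider (\ref{lin1})--(\ref{lin2}) with $\partial_t=\lambda$, with arbitrary sources, and with $P=0$ at $x=1$. Let $f_w$ and $g_w$ be the sources in the two equations for $w$. Solve $Dw^\circ=f_w$ with $w^\circ|_{x=0}=g_w$. This solution operator is uniformly bounded for $\xi\ge-\kappa$ and commutes with derivatives on $\Sigma$. The substitution $w=w^\circ+\nabla\phi$ reduces the system to the model problems, with $-a\,\dv w^\circ$ added to $f_1$. By (\ref{res}), the full system has a holomorphic solution operator that loses at most five powers of $1+|\lambda|+\sqrt{-\Delta}$.

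Extend $L_0W$ and $B_0(W,\psi)$ across $t=T$ by a higher-order reflection, and cut them off before $T+1$. This increases their weighted $H^8$ norms by a factor independent of $T$. We apply the Laplace transform, the solution operator, and the inverse transform on the line $\xi=-\kappa$. By the Paley--Wiener theorem, the resulting solution $(\tilde W,\tilde\psi)$ vanishes for $t\le-1$. By Plancherel's theorem it satisfies the asserted bound, and so do its first tangential derivatives. The equation then gives $e^{\kappa t}\tilde W\in H^1$. Lemma \ref{basic}, applied to the difference, shows that $(\tilde W,\tilde\psi)=(W,\psi)$ for $t\le T$.
\prfe

It remains to verify (\ref{ms}) at bounded frequencies.

\begin{lemma}\label{thin}
There is $\eps_0\in(0,\bar\eps]$, independent of $\theta_0$, such that {\rm(\ref{ms})} holds for $0<\eps\le\eps_0$.
\end{lemma}
\prf
{\bf The limit $\eps=0$.} Now $a=c=1$, $u=M=M_+$ and $\nu=0$. The equations are $DP+v'=k^2\phi$, $Dv+P'=0$ and $D\phi=-P$. Hence
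\[
D^2P=P''-k^2P,\qquad P'-MDP=-\lambda v-Mk^2\phi .
\]
Put $\Lambda=\lambda/(1-M^2)$, $\mu^2=\Lambda^2+k^2/(1-M^2)$ and $P=e^{M\Lambda x}\tilde P$. Then $\tilde P''=\mu^2\tilde P$. For $\phi(0)=1$, the relations (\ref{m2}), (\ref{P0}) and (\ref{normal}) give
\[
\tilde P(0)=-2M^2\Lambda,\qquad v(0)=M(1+M_-^{-2})\Lambda,\qquad \tilde P'(0)=-M(\mu^2+M_-^{-2}\Lambda^2).
\]
Therefore
\begin{equation}\label{E0}
E_0(\lambda,k)=-Me^{M\Lambda}\Big\{2M\Lambda\cosh\mu+(\mu^2+M_-^{-2}\Lambda^2)\frac{\sinh\mu}{\mu}\Big\}.
\end{equation}

We show that the only zero with $\xi\ge0$ is $(\lambda,k)=(0,0)$. If $\lambda=0$ and $k>0$, the bracket equals $\mu\sinh\mu>0$. Let $\lambda\ne0$. If $\mu=0$, the bracket is $\Lambda(2M+M_-^{-2}\Lambda)\neq0$. If $\mu\ne0$ and $\sinh\mu=0$, it is $\pm2M\Lambda\ne0$. In all other cases we divide it by $\Lambda\sinh\mu$ and obtain
\begin{equation}\label{coth}
2M\coth\mu+\frac\mu\Lambda+M_-^{-2}\frac\Lambda\mu .
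\end{equation}
For $\xi>0$ we can choose $\re\mu>0$. As $\mu^2$ and $\Lambda^2$ have the same imaginary part, $\re(\mu\bar\Lambda)>0$. So all three terms have positive real part. For $\xi=0$ we can choose either $\mu>0$, or $\mu$ imaginary with $\mu/\Lambda>0$. In both cases (\ref{coth}) again has positive real part.

{\bf The value $\lambda=0$.} Let $\eps>0$ and $\phi(0)=1$. Then $\sigma_0>0$, and $\phi'(0)>0$ by (\ref{P0}). Equation (\ref{weq}) reads
\[
u\Big(\frac{1-M^2}u\phi'\Big)'=k^2a\phi+\sigma_0u(hu^{-2})' .
\]
The right side is positive as long as $\phi>0$. Hence $\phi'>0$ on $[0,1]$, and $E_\eps(0,k)=-u(1)\phi'(1)<0$.

{\bf Conclusion.} By (\ref{far}) and Lemma \ref{hf}, the zeros of $E_\eps$ with $\xi\ge0$ and $k\in\K$ lie in a fixed compact set. By continuity they tend to $(0,0)$ as $\eps\to0$, uniformly in $\theta_0$. Formula (\ref{E0}) shows that $\partial_\lambda E_0(0,0)<0$. Thus $\re\partial_\lambda E_\eps<0$ on a fixed disc about $\lambda=0$ when $k$ and $\eps$ are small. In particular $E_\eps(\cdot,k)$ is injective on this disc. Since zeros come in conjugate pairs, any zero there is real. But $E_\eps(\lambda,k)\le E_\eps(0,k)<0$ for real $\lambda\ge0$ in the disc.
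\prfe

\begin{lemma}\label{radial}
Let $n=2$ and $1<\gamma\le5/3$. Then $E_\eps(\lambda,0)\ne0$ for $\xi\ge0$ and all $0<\eps\le\bar\eps$.
\end{lemma}
\prf
The zeros in $\xi\ge0$ stay in a fixed bounded set, and by Lemma \ref{thin} there are none for small $\eps$. By the argument principle it suffices to exclude zeros on the imaginary axis. Suppose that $E_\eps(i\eta,0)=0$, and take the corresponding solution with $\phi(0)=1$. Then $|\sigma|=|\sigma_0|$ on $[0,1]$. With $H=|F|^2+u^2c^2|G|^2$, the equations (\ref{m1}) give
\[
\re(F\bar G)'=-h'\,\re(\sigma\bar G),\qquad H'=(u^2c^2)'|G|^2-2h'\,\re(\sigma\bar F).
\]
Here $h'=-uu'>0$ and $(u^2c^2)'=2uu'(c^2-\frac{\gamma-1}2u^2)<0$. It follows that
\[
u|G|\le\sqrt H\le\sqrt{H(0)}+\tfrac12M_+^2|\sigma_0| .
\]
At the exit $\re(F\bar G)=|v|^2\ge0$. Hence $J:=-\re(F\bar G)(0)$ satisfies
\begin{equation}\label{J}
J\le\int_0^1h'|\sigma_0||G|\le\Big(1-\frac{u(1)}{u(0)}\Big)M_+|\sigma_0|\Big(\sqrt{H(0)}+\tfrac12M_+^2|\sigma_0|\Big).
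\end{equation}

Write $d=\gamma-1\le2/3$. From (\ref{m2}),
\begin{gather*}
J=d\nu^2+\beta(1-z)\eta^2>0,\qquad |\sigma_0|^2=d^2\nu^2+4z^2\eta^2,\\
H(0)=(1+d^2M_+^2)\nu^2+\big(\beta^2+M_+^2(1-z)^2\big)\eta^2 .
\end{gather*}
By (\ref{normal}) we have $z<d/(d+2)$, so $4z^2/(1-z^2)<d^2/(1+d)\le2d/5$. Also $\beta\le1-z$. Let $\varkappa=\max(M_+^2,2/5)$. Comparing the coefficients of $\nu^2$ and $\eta^2$, we find
\begin{align*}
\frac{M_+^2|\sigma_0|^2}J&\le\max\Big(dM_+^2,\frac{4z^2}{1-z^2}\Big)\le d\varkappa,\\
\frac{H(0)}J&\le\max\Big(\frac{1+d^2M_+^2}d,\frac\beta{1-z}+\frac{1-z}{1+z}\Big)\le\frac{13}{9d}.
\end{align*}
Thus (\ref{J}) implies
\begin{equation}\label{contr}
1\le\Big(1-\frac{u(1)}{u(0)}\Big)\frac{\sqrt{13\varkappa}+\varkappa}3 .
\end{equation}

For $m=1$ we have $M_*^2/(1-M_*^2)^2=2/(\gamma+1)\in[3/4,1)$, and so $1/3\le M_*^2<2/5$. If $M_+<M_*$, then $\varkappa=2/5$ and the right side of (\ref{contr}) is less than $0.9$. Otherwise (\ref{nt}) gives $u(1)/u(0)>u(1)/c(1)>M_*>1/2$, and the right side is less than $(\sqrt{13}+1)/6<0.8$. In both cases we have a contradiction.
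\prfe

\section{Global stability}\label{sec:global}
\noindent{\em Proof of Theorem \ref{crit}.}
Let $K_0$ and $\kappa$ be given by Lemmas \ref{basic} and \ref{decay}. Neither depends on $s$, so we may fix an integer
\begin{equation}\label{choice}
s\ge48(K_0+\kappa)/\kappa .
\end{equation}
Let $N=2s+6$ and $\kappa_0=3\kappa/4$. We may assume that $\delta>0$, and we extend the local solution to negative times by Lemma \ref{ext}. Set
\[
\Psi(t)=\|W\|_{C^9([t-1,t]\times[0,1]\times\Sigma)}+\|\psi\|_{C^9([t-1,t]\times\Sigma)} .
\]
Let $T_*$ be the supremum of all $T$ such that a smooth solution exists on $[0,T]$ and satisfies
\begin{equation}\label{boot}
\Psi(t)\le\delta^{2/3}e^{-\kappa_0t},\qquad 0\le t\le T.
\end{equation}
By (\ref{extb}), $T_*>0$ for small $\delta$. Let $0\le T<T_*$. The constants below do not depend on $T$ or $\delta$.

{\bf High-order bound.} By (\ref{boot}) and (\ref{extb}), $\A\le C\delta^{2/3}$. The chain rule, (\ref{moser}) and (\ref{poin}) give, for every $j$ and $K$,
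\begin{equation}\label{Y}
|Y|_j\le C_j\|W_-\|_{C^j}\big(e^K+K^{-1}\E_{j,K}\big).
\end{equation}
Lemma \ref{high} with $K=K_0$ now yields $\E_{s,K_0}\le C\delta+C\delta^{2/3}\E_{s,K_0}$. For small $\delta$ we obtain
\begin{equation}\label{up}
\E_{s,K_0}(T)\le C\delta .
\end{equation}

{\bf Decay.} We write the equations as
\begin{align*}
L_0W&=f+(L_0-L(X))W,\\
B_0(W,\psi)&=g-\big(\RH(X,Y)-\RH(X,0)\big)-\big(\RH(X,0)-\partial_X\RH(0,0)X\big).
\end{align*}
The terms $f$, $g$ and $\RH(X,Y)-\RH(X,0)$ are $O(\delta)$ in $C^8$ and vanish for $t\ge T_0$. The other two terms are quadratic, and their $C^8$ norms over $[t-1,t]$ are at most $C\Psi(t)^2$. Since $2\kappa_0>\kappa$, Lemma \ref{decay} gives
\begin{equation}\label{down}
\D_\kappa(T)\le C\delta+C\delta^{4/3}\le C\delta .
\end{equation}

Consider a slab $[t-1,t]$ with $0\le t\le T$. By (\ref{up}) and (\ref{down}), the pair $(W,\psi)$ has $H^s$ norm at most $C\delta e^{K_0t}$ and $L^2$ norm at most $C\delta e^{-\kappa t}$ there. The slab has dimension at most four, so $H^{12}$ embeds in $C^9$. By interpolation and (\ref{choice}),
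\begin{equation}\label{better}
\Psi(t)\le C\delta\exp\Big(-\kappa t+\frac{12}s(K_0+\kappa)t\Big)\le C\delta e^{-\kappa_0t}.
\end{equation}
We choose $\delta_0$ so small that $C\delta\le\frac12\delta^{2/3}$ for $\delta\le\delta_0$.

{\bf Existence.} Suppose that $T_*<\infty$. Given any $j\ge2$, apply Lemma \ref{high} at order $j$ together with (\ref{Y}). If $K$ is large, depending on $j$ and on the data, all terms containing $\E_{j,K}$ are absorbed. Hence $\E_{j,K}(T)$ stays bounded as $T\uparrow T_*$. The solution therefore extends smoothly to $t=T_*$, where it provides small, smooth and compatible data. By (III) it continues past $T_*$. By (\ref{better}) and the continuity of $\Psi$, so does the bound (\ref{boot}). This contradicts the definition of $T_*$. Thus $T_*=\infty$, and (\ref{better}) implies (\ref{conclusion}).

{\bf Uniqueness.} The set of times up to which another piecewise smooth solution agrees with ours is closed, and it is open by (III). In particular mirror symmetry of the data is preserved. For $n=2$, symmetric data therefore give a solution in the nozzle that slips along the walls.
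\prfe

\noindent{\em Proof of Theorem \ref{main}.}
In case (a) we have $M_+\ne M_*$, so (\ref{nt}) holds for some $\bar\eps>0$ depending only on $n,\gamma,M_-$. By Lemma \ref{thin}, the shock is non-trapping and mode stable for $\eps\le\eps_0$.

In case (b) take $\bar\eps=\eps$ and suppose that $\theta_0\le\pi\eps/\zeta_0$. Recall that $\zeta_0$ does not depend on $\theta_0$. Every nonzero $k\in\K$ then satisfies $k\ge\zeta_0$, and (\ref{ms}) holds for such $k$ by (\ref{far}) and Lemma \ref{hf}. For $k=0$ it holds by Lemma \ref{radial}.

In both cases Theorem \ref{crit} applies.
\prfe

\end{document}
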